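\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{\bf On the failure of global linearization for analytic diffeomorphisms of the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Herman--Yoccoz theorem does not extend to analytic diffeomorphisms of the two-dimensional torus. An explicit family of area-preserving trigonometric maps contains diffeomorphisms which are topologically conjugate to a badly approximable rotation, but are not $C^1$ conjugate to it. The proof is a renormalization scheme based on slow passage through resonances.
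\end{abstract}

\section{Introduction and main results}

One of the oldest problems involving small divisors is to decide when an analytic diffeomorphism of $\T^d=\R^d/\Z^d$ is analytically conjugate to a rotation $R_\omega(z)=z+\omega$. The problem has a local side, where the diffeomorphism is assumed to be close to $R_\omega$, and a global side, where it is not.

The local theory begins with Arnold \cite{A}, who treated Diophantine rotations. For $d=1$ Yoccoz \cite{Y3} proved that the optimal arithmetic condition is that of Bryuno. For $d\ge2$ Argentieri and Corsi \cite{AC} recently gave a sufficient condition weaker than Bryuno's.

On the circle the global theory consists of two steps. By Denjoy's theorem \cite{D}, an analytic diffeomorphism with irrational rotation number is topologically conjugate to a rotation. By the theorem of Herman \cite{H1} and Yoccoz \cite{Y1}, the conjugacy is analytic as soon as the rotation number is Diophantine.

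In higher dimension the first step fails. Herman \cite{H2} found analytic diffeomorphisms of $\T^2$ with a rotation vector and a nonzero Lyapunov exponent; this is the lack of globality of KAM theory discussed in \cite{AC}. A substitute is J\"ager's theorem \cite{J}: an area-preserving homeomorphism of $\T^2$ whose orbits have bounded deviation from those of a minimal rotation is semi-conjugate to it. For Liouville vectors the semi-conjugacy need not be injective, even for analytic maps \cite{WY}.

These examples are not topologically conjugate to rotations, so they say nothing about the second step. The corresponding problem is raised in the survey of Fayad and Krikorian \cite{FK}. In the analytic category it reads:

\begin{quote}
\emph{If an analytic diffeomorphism of $\T^d$ is topologically conjugate to a Diophantine rotation, must the conjugacy be analytic?}
\end{quote}

We answer this question in the negative for every $d\ge2$. In dimension two the example preserves area, and its rotation vector satisfies the strongest possible Diophantine condition.

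We write $e(t)=e^{2\pi it}$, $\|t\|=\operatorname{dist}(t,\Z)$, and $|\cdot|$ for the maximum norm.

\begin{definition}
A vector $\omega\in\R^d$ is \emph{Diophantine} if there are $c,\tau>0$ such that $\|\omega\cdot\ell\|\ge c|\ell|^{-\tau}$ for all $\ell\in\Z^d\setminus\{0\}$. It is \emph{badly approximable} if one can take $\tau=d$.
\end{definition}

\begin{theorem}\label{all}
For every $d\ge2$ there is an analytic volume-preserving diffeomorphism of $\T^d$ which is topologically conjugate to a Diophantine rotation, and is not $C^1$ conjugate to any rotation. For $d=2$ the rotation vector can be taken badly approximable.
\end{theorem}

The rotation vectors that we use are the following.

\begin{definition}
For a large integer $k$, let $\alpha$ be the smallest root of
\[
t^3-(k+3)t^2+(5k+1)t-1,
\]
and set $\rho:=(1-k\alpha+\alpha^2)/2$ and $\omega:=(\alpha,\rho)$.
\end{definition}

The polynomial is irreducible, since $\pm1$ are not roots. Hence $1,\alpha,\rho$ is a basis of a cubic field, and taking norms shows that $\omega$ is badly approximable. One has $1/\alpha=5k+O(1)$, $\rho=2/5+O(1/k)$, and
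\begin{equation}\label{fixed}
\frac{2\rho-1}{\alpha}=\alpha-k,\qquad \frac{3\rho-1}{\alpha}=\rho+k .
\end{equation}
Consider the area-preserving maps $f_{M,\e}(x,y)=(x',y')$ given by
\begin{equation}\label{model}
y'=y+\rho+M\cos2\pi x,\qquad x'=x+\alpha+\e\cos2\pi y' .
\end{equation}
Our main result is the following.

\begin{theorem}\label{main}
There is $\Lambda>0$ such that, for all large $k$ and for $\e=\Lambda\alpha^{3/4}$, there is a Cantor set of values of $M$ for which $f=f_{M,\e}$ has the following properties.
\begin{enumerate}
\item There is a homeomorphism $H$ of $\T^2$, H\"older continuous together with its inverse, such that $H^{-1}\circ f\circ H=R_\omega$.
\item $H$ is not H\"older continuous of exponent $3/5$.
\item $\sup_{j\in\Z}\|Df^j\|_{C^0}=\infty$.
\end{enumerate}
\end{theorem}

Property 3 excludes a $C^1$ conjugacy to a rotation, so Theorem \ref{all} follows for $d=2$. For $d>2$ take $f\times R_\beta$, where $\beta\in\R^{d-2}$ has algebraic entries which, together with $1,\alpha,\rho$, are rationally independent. The vector $(\omega,\beta)$ is Diophantine by Liouville's inequality.

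\begin{remark}
Here is the mechanism. Under \eqref{model} the variable $x$ drifts slowly. Meanwhile the frequency $\rho+M\cos2\pi x$ of $y$, with $M\approx1/9$, crosses each of the resonances $1/2$ and $1/3$ twice. Crossing $1/l$ produces a jump in $x$ of order $\e^l\alpha^{-1/2}$. Measured in units of $\alpha$, this is of order $1$ for $l=2$ and of order $\e$ for $l=3$. The return map to a vertical strip of width $\alpha$ is therefore again the product of a large shear and a small one, as in \eqref{model}. Its two amplitudes result from the interference of pairs of crossings, and they can be tuned by tiny changes of $M$. In this way the map reproduces itself at all scales.
\end{remark}

A few further comments are in order.

\medskip\noindent
{\bf Persistence.} Theorem \ref{main} holds for every analytic one-parameter family close enough to \eqref{model} which preserves area and has mean rotation vector $\omega$; see Definition \ref{adm}. Within this class of maps the phenomenon has codimension at most one.

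\medskip\noindent
{\bf Other rotation vectors.} Conjugating by $SL(2,\Z)$ gives examples for a dense set of badly approximable vectors. The construction does use the arithmetic of $\omega$, and it does not decide the question for almost every vector.

\medskip\noindent
{\bf Related renormalization schemes.} The closest earlier result known to us is Koch's theorem \cite{K} on non-smooth golden invariant tori of analytic Hamiltonians with two degrees of freedom. It rests on a computer-assisted proof, and there it is the invariant torus that fails to be smooth. The idea of renormalizing a system of two resonances into another one is due to Escande and Doveil \cite{ED}; see \cite{MMS} for an approximate scheme with three frequencies. Helffer and Sj\"ostrand \cite{HS} used a small frequency to make a critical renormalization computable, for the Harper equation. Jumps at resonance crossings are classical in averaging theory \cite{N}, and the gluing of a fundamental strip is modelled on Yoccoz \cite{Y2}. We rely on none of these results, and the proof needs no computer.

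\medskip

Section \ref{seccrit} gives a criterion, in terms of an infinite sequence of renormalizations, for the conclusions of Theorem \ref{main}. In Section \ref{secex} we fix the constants and deduce the theorem from a single renormalization step. That step is proved in Section \ref{secren}. Appendix \ref{app} contains two facts on the mean rotation vector.

\section{A class of diffeomorphisms which are topologically but not smoothly linearizable}\label{seccrit}

We work with lifts, that is, with diffeomorphisms $F$ of $\R^2$ commuting with the integer translations. If $F$ preserves area, its \emph{mean rotation vector} is $\int_{\T^2}(F-\id)$. For $Z=(X,Y)$ we set
\[
a(Z):=3X-2Y,\qquad b(Z):=Y-X,\qquad \cB:=\{Z\in\R^2:0\le a(Z)\le5k+5\},
\]
so that $Z=a(Z)(1,1)+b(Z)(2,3)$. Given $\delta>0$, a $C^1$ arc is called \emph{steep} if it is a graph over a vertical interval of length at most $1$, with slope at most $\delta$ in absolute value. The length of that interval is its \emph{height}.

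\begin{proposition}\label{crit}
Let $k$ be large. Let $F_n$, $n\ge0$, be area-preserving lifts with mean rotation vector $\omega$ and $|F_n-\id|\le1$. Suppose that there are diffeomorphisms $\Psi_n$ of $\R^2$, a norm $|\cdot|_*$ and constants $K>1$, $\delta>0$ such that each triple $(F,F',\Psi)=(F_n,F_{n+1},\Psi_n)$ satisfies the following.
\begin{enumerate}
\item With $Q:=F'-(k,-k)$, for all $Z$ one has
\begin{gather*}
\Psi(Z+(1,1))=F(\Psi(Z)),\qquad \Psi(Z+(2,3))=\Psi(Z)+(0,1),\\
\Psi(Q(Z))=\Psi(Z)-(1,0).
\end{gather*}
\item $|\Psi(Z)-\Psi(Z')|_*\le\frac12|Z-Z'|_*$ for all $Z\in\cB$ and $Z'\in\R^2$.
\item $\Psi^{-1}$ is $K$-Lipschitz on each ball of radius $1/K$ centred in $\Psi(\cB)$.
\item Every steep arc of height $h$ has two integer translates whose images under $\Psi$ are steep, one of height at least $0.41h$ and the other of height at most $0.21h$.
\end{enumerate}
Then the diffeomorphism of $\T^2$ induced by $F_0$ has properties 1--3 of Theorem \ref{main}.
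\end{proposition}

Let $G_n$ be the group generated by $F_n$ and the integer translations. Condition 1 says that $\Psi_n$ conjugates $G_{n+1}$ onto $G_n$. Conditions 2 and 3 will give the conjugacy, and condition 4 its lack of regularity. In this section all distances refer to $|\cdot|_*$, and constants may depend on $k$. Set
\[
\Delta_n(z,z'):=\sup_{j\in\Z}|F_n^jz-F_n^jz'|_* .
\]

\begin{lemma}\label{dev}
There is $D>0$ such that, for all $n,j$ and all points,
\begin{gather}
|F_n^jz-F_n^jz'-(z-z')|_*\le D,\label{dev1}\\
\Delta_n(\Psi_nZ,\Psi_nZ')\le\tfrac12\Delta_{n+1}(Z,Z').\label{dev2}
\end{gather}
\end{lemma}

\begin{proof}
The map $Q$ decreases $a$ by an amount between $5k-5$ and $5k+5$. Hence, given $Z$ and $j$, there is $i\in\Z$ with $Q^i(Z+j(1,1))\in\cB$. If $Z\in\cB$ we can take $|i|\le|j|/2+1$. Conditions 1 and 2 give
\begin{equation}\label{key}
|F_n^j\Psi_nZ-F_n^j\Psi_nZ'|_*\le\tfrac12|F_{n+1}^iZ-F_{n+1}^iZ'|_*,
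\end{equation}
which proves \eqref{dev2}.

Let $D_n(T)$ be the supremum of the left side of \eqref{dev1} over $z,z'$ and $|j|\le T$. That expression is periodic in $z$ and in $z'$ separately. So we may assume that $z=\Psi_nZ$ and $z'=\Psi_nZ'$, with $Z,Z'$ in the compact set $\cB\cap\{0\le b\le1\}$. Then \eqref{key} gives
\[
D_n(T)\le C+\tfrac12D_{n+1}(T/2+1).
\]
Since $D_n(3)$ is bounded uniformly in $n$, iteration yields \eqref{dev1}.
\end{proof}

Let $A$ be the linear map $A(Z):=a(Z)\,\omega+b(Z)(0,1)$. By \eqref{fixed},
\begin{equation}\label{Arel}
A(1,1)=\omega,\qquad A(2,3)=(0,1),\qquad A(\omega-(k,-k))=-(1,0).
\end{equation}
Its determinant is $\alpha$. Its trace tends to $1/5$ as $k\to\infty$, so its spectral radius is less than $0.21$ for large $k$.

\begin{lemma}\label{semi}
There are H\"older maps $\pi_n:\R^2\to\R^2$, commuting with the integer translations, such that $\pi_n\circ F_n=\pi_n+\omega$ and $|\pi_n-\id|_*\le D$. Moreover $\pi_n\circ\Psi_n-A\circ\pi_{n+1}$ is constant.
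\end{lemma}

\begin{proof}
Let $|z-z'|_*\le K^{-p}$. We can translate the pair so that $z\in\Psi_n(\cB)$, pull it back by $\Psi_n$, and repeat. By condition 3, after $p$ steps we have a pair at distance at most $1$. Lemma \ref{dev} then gives $\Delta_n(z,z')\le2^{-p}(1+D)$. Thus the iterates of $F_n$ are uniformly H\"older.

The function $F_n^j-\id$ has mean $j\omega$, so $|F_n^j-\id-j\omega|_*\le D$ by \eqref{dev1}. We take for $\pi_n$ a uniform limit point of the averages $\frac1J\sum_{j=0}^{J-1}(F_n^j-j\omega)$.

The orbits of $G_n$ are dense. Indeed, pull back any two points $z,z'$ by $\Psi_n\circ\dots\circ\Psi_{n+p-1}$. An integer translation brings the first preimage within a fixed distance $C$ of the second. The corresponding $g\in G_n$ satisfies $|gz-z'|_*\le2^{-p}(C+D)$, by Lemma \ref{dev}.

Finally, $\pi_n\circ\Psi_n-A\circ\pi_{n+1}$ is $G_{n+1}$-invariant by condition 1 and \eqref{Arel}. Being continuous, it is constant.
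\end{proof}

\begin{proof}[Proof of Proposition \ref{crit}]
Set $\Psi^{(n)}:=\Psi_0\circ\dots\circ\Psi_{n-1}$. If $z=\Psi^{(n)}Z$ and $z'=\Psi^{(n)}Z'$, then
\begin{equation}\label{scal}
\pi_0z-\pi_0z'=A^n(\pi_nZ-\pi_nZ').
\end{equation}
Together with Lemma \ref{dev} this gives, for every $n$,
\[
|z-z'|_*\le2^{-n}\big(\|A^{-1}\|_*^n\,|\pi_0z-\pi_0z'|_*+3D\big).
\]
Hence $\pi_0$ is injective and its inverse is H\"older. It is onto because it has degree one. Property 1 follows with $H=\pi_0^{-1}$.

Let $\gamma$ be a vertical unit segment. Apply condition 4 to $\Psi_{n-1},\dots,\Psi_0$ in turn, always with the first choice or always with the second. We obtain two steep arcs $\gamma'$ and $\gamma''$, of heights at least $0.41^n$ and at most $0.21^n$. Both are images of $\Psi^{(n)}(\gamma)$ under elements of $G_0$.

By \eqref{scal}, the endpoints of $\gamma'$ have $\pi_0$-images at distance $O(0.21^n)$. Since $0.21^{3/5}<0.4$, property 2 follows. Some iterate of $F_0$ maps $\gamma''$ onto a translate of $\gamma'$, and this gives property 3.
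\end{proof}

\section{Construction of the example}\label{secex}

Set $M_*:=1/9$, $x_*:=-1/8$ and $\nu_*(x):=\frac25+\frac19\cos2\pi x$. We split a period into
\[
I_2:=[-\tfrac18,\tfrac18],\qquad I_3:=[\tfrac18,\tfrac78].
\]
One checks that
\begin{equation}\label{theta}
|1-2\nu_*|<\theta_l\ \text{ on }I_l,\qquad\text{where }\theta_2:=0.05,\quad\theta_3:=0.43 .
\end{equation}
Moreover $\nu_*$ is never an integer, and on $I_3$ neither is $2\nu_*$ nor $4\nu_*$.

On $I_l$ the only integer value of $l\nu_*$ is $1$. It is attained at two points $\xi_1<\xi_2$ of $I_2$, where $\cos2\pi x=9/10$, and at two points $\xi_3<\xi_4$ of $I_3$, where $\cos2\pi x=-3/5$. Put $l_1=l_2=2$, $l_3=l_4=3$, and
\[
s_c^*:=l_c\int_{x_*}^{\xi_c}\cos2\pi x\,dx\qquad(c=1,\dots,4).
\]
Then
\begin{equation}\label{slopes}
s_2^*-s_1^*=\frac{\sqrt{19}}{5\pi},\qquad s_4^*-s_3^*=-\frac{12}{5\pi},
\end{equation}
and the ratio of these two numbers is irrational.

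The first lemma shows that the single harmonic in \eqref{model} excites both resonances.

\begin{lemma}\label{coef}
Let $\lambda=e(\nu_*(x))$ and $g(x,z)=(x+\lambda z/2,\lambda z)$. Let $I=x+O(z)$ be holomorphic near $(\xi_c,0)$, with
\[
I\circ g-I=U(x)z^{l_c}+O(z^{l_c+1}).
\]
Then $U_c:=U(\xi_c)$ does not depend on $I$, and $|U_1|=|U_2|>0$, $|U_3|=|U_4|>0$.
\end{lemma}

\begin{proof}
Write $I=x+\sum_{j\ge1}\chi_j(x)(z/2)^j$. The coefficients of $(z/2)^j$ in $I\circ g-I$, for $j=1,2,3$, are
\[
\lambda+(\lambda-1)\chi_1,\quad \lambda^2\chi_1'+(\lambda^2-1)\chi_2,\quad \lambda^3(\tfrac12\chi_1'+\chi_2)'+(\lambda^3-1)\chi_3 .
\]
The first vanishes, so $\chi_1=\lambda/(1-\lambda)$ and $\chi_1'=-i\pi\nu_*'/(2\sin^2\pi\nu_*)$. Thus $U_c=-i\pi\nu_*'(\xi_c)/8$ for $c=1,2$.

For $c=3,4$ the second coefficient vanishes too, whence
\[
\tfrac12\chi_1'+\chi_2=\frac\pi4\,\nu_*'\,h(\nu_*),\qquad h(\nu):=\frac{\cot2\pi\nu}{\sin^2\pi\nu}.
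\]
Therefore $U_c=\frac\pi{32}\big(\nu_*''(\xi_c)h(\frac13)+\nu_*'(\xi_c)^2h'(\frac13)\big)$. Here $\nu_*''(\xi_c)=4\pi^2/15$, $h(\frac13)=-4/(3\sqrt3)$ and $h'(\frac13)=-8\pi/3$. Hence $U_3=U_4<0$.
\end{proof}

Set $b_c:=|U_c|\,l_c^{-3/2}|\nu_*'(\xi_c)|^{-1/2}$. From now on we fix $\Lambda$ such that $\Lambda^2b_c\ge1$ for all $c$, and we put
\[
\e:=\Lambda\alpha^{3/4},\qquad L:=\frac1{2\pi}\log\frac1\e .
\]

The second lemma deals with interference. Given data $(B_c,s_c)\in\C\times\R$, $c=1,\dots,4$, write $B_c^+=B_c$, $B_c^-=\overline{B_c}$, and
\begin{equation}\label{pq}
p_\pm(m):=\sum_{c=1,2}B_c^\pm e(\pm s_cm),\qquad q_\pm(m):=\sum_{c=3,4}B_c^\pm e(\pm s_cm).
\end{equation}
We call the data \emph{balanced} if there is $E\in[1,2]$ such that $s_c=s_c^*$ and $|B_c|=\Lambda^2b_cE^{l_c}$ for all $c$. Balanced data form a compact set. A holomorphic map is called \emph{real} if it is real at real points.

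\begin{lemma}\label{tune}
There are $r\in(0,10^{-3})$ and $C_0,\eta_0>0$ such that the following holds for all data within distance $\eta_0$ of balanced ones. Let $\mathbb D:=\{M\in\C:|M-M_*|<r\}$. There are two real holomorphic injections $m:\mathbb D\to\{|m|<C_0\}$ with disjoint images such that, for each of them,
\[
p_\pm(m(M'))=\tfrac12M'e(\pm\beta),\qquad q_\pm(m(M'))=\tfrac12E'e(\pm\beta').
\]
Here $\beta,\beta',E'$ are real holomorphic functions of $M'\in\mathbb D$, with $|\beta|,|\beta'|\le C_0$, $|E'|\le3$ and $E'(M_*)\in[1,2]$.
\end{lemma}

\begin{proof}
For balanced data and real $m$ there are phases $\vartheta,\vartheta'$ such that
\begin{align*}
2|p_+(m)|&=4|B_1|\,|\cos(\pi(s_2^*-s_1^*)m+\vartheta)|,\\
2|q_+(m)|&=4|B_3|\,|\cos(\pi(s_4^*-s_3^*)m+\vartheta')| .
\end{align*}
Since $|B_1|\ge1$, the first function equals $M_*$, with nonzero derivative, along a progression of difference $1/(s_2^*-s_1^*)$. By \eqref{slopes}, the values of the second function along this progression are dense in $[0,4|B_3|]$. As $|B_3|\ge1$, two of its terms satisfy $1<2|q_+|<2$.

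Near each of these terms, $M':=2\sqrt{p_+p_-}$ is a real holomorphic coordinate. Put $E':=2\sqrt{q_+q_-}$, $e(\beta):=2p_+/M'$ and $e(\beta'):=2q_+/E'$. By the implicit function theorem, the construction works with the same $r$ and $C_0$ for all nearby data. Compactness concludes the proof.
\end{proof}

\begin{definition}\label{adm}
Let $\eta>0$. A family $(F_M)_{M\in\mathbb D}$ is \emph{$\eta$-admissible} if the following holds.
\begin{enumerate}
\item $F_M(x,y)$ is real holomorphic on $\{M\in\mathbb D,\ |\Im x|<1,\ |\Im y|<L\}$, and $F_M-\id$ is $\Z^2$-periodic.
\item $\det DF_M=1$ and $\int_{\T^2}(F_M-\id)=\omega$.
\item $|F_M-f_{M,\e E(M)}|\le\eta$ on this domain, for some real holomorphic $E$ with $|E|\le3$ and $E(M_*)\in[1,2]$.
\end{enumerate}
\end{definition}

The family \eqref{model} is admissible, with $E=1$. For real $M$ and small $\eta$, an admissible $F_M$ is a diffeomorphism of $\R^2$ with $|F_M-\id|\le1$. The renormalization step is the following.

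\begin{proposition}\label{step}
There is $\eta>0$ such that, for every large $k$, there are a norm $|\cdot|_*$ and constants $K,\delta$ with the following property. Given an $\eta$-admissible family $(F_M)$, there are two real holomorphic injections $m:\mathbb D\to\{|m|<C_0\}$ with disjoint images, and for each of them an $\eta$-admissible family $(F'_{M'})$. For each real $M'\in\mathbb D$ there is a diffeomorphism $\Psi$ of $\R^2$ such that
\[
\big(F_{M_*+\alpha m(M')},\ F'_{M'},\ \Psi\big)
\]
satisfies conditions 1--4 of Proposition \ref{crit}.
\end{proposition}

\begin{proof}[Proof (Proposition \ref{step} implies Theorem \ref{main})]
By Cauchy's estimate, for large $k$ the maps $M'\mapsto M_*+\alpha m(M')$ send the interval $[M_*-r/2,M_*+r/2]$ into itself, with derivative at most $1/2$ in absolute value.

Start from \eqref{model} and apply Proposition \ref{step} repeatedly, making either choice each time. This produces a binary tree of nested intervals, which defines a Cantor set. Each point $M_0$ of this set determines a sequence of admissible families and of real parameters $M_n=M_*+\alpha m_n(M_{n+1})$. The corresponding maps satisfy the hypotheses of Proposition \ref{crit}.
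\end{proof}

\section{The renormalization scheme}\label{secren}

We now prove Proposition \ref{step}. Fix an $\eta$-admissible family, with $\eta$ small compared with $r$. Constants in $O(\cdot)$ do not depend on $k$, on $\eta$ or on the family, and $o(1)$ tends to zero uniformly as $k\to\infty$. Since $k$ is chosen last, we absorb terms $o(1)$ into $O(\eta)$ when convenient. Recall that $\alpha$ is a constant multiple of $\e^{4/3}$, so that
\[
\e^{1.7}=o(\alpha),\qquad \e^{2.85}=o(\alpha^2).
\]

Write $F=F_M$, and let $\nu(x)$ be the average over $y\in\T$ of the second component of $F-\id$. Then
\begin{equation}\label{nu}
\nu(x)=\rho+M\cos2\pi x+O(\eta),\qquad\int_0^1\nu(x)\,dx=\rho .
\end{equation}
For $M=M_*$, let $x^{(c)}=\xi_c+O(\eta)$ be the solution of $l_c\nu=1$ near $\xi_c$. We call these four real points the \emph{crossings}.

\subsection{Normal forms}

\begin{lemma}\label{nf}
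For $l=2,3$ there are real holomorphic coordinates, depending holomorphically on $M\in\mathbb D$ and still denoted by $(x,y)$, in which
\begin{equation}\label{form}
F(x,y)=(x+\alpha+u,\ y+\nu(x)+v)
\end{equation}
and, for $|\Im y|\le\theta_lL+O(1)$,
\begin{equation}\label{nfest}
u=\e^l\sum_\pm U_\pm(x)e(\pm ly)+O(\e^{2.85}),\qquad u,v=O(\e^{1.7}).
\end{equation}
Here $x$ ranges over a fixed complex neighbourhood of $\R$ if $l=2$, and of $I_3$ if $l=3$. The functions $U_\pm$ are holomorphic and $O(1)$. For $M=M_*$ and $l_c=l$ they satisfy
\begin{equation}\label{Uval}
U_+(x^{(c)})=\overline{U_-(x^{(c)})}=E(M_*)^lU_c+O(\eta).
\end{equation}
The first change of coordinates commutes with the integer translations. The two systems differ from each other by $O(\e^{1.9})$ for $|\Im y|\le\theta_2L+O(1)$, and from the original one by $O(\e^{1-\theta})$ for $|\Im y|\le\theta L+O(1)$, $0\le\theta\le\theta_l$.
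\end{lemma}

\begin{proof}
Put $z=\e e(y)$ and $w=\e e(-y)$, so that $zw=\e^2$. Call a function \emph{tame} if it is given by a function of $(x,z,w)$ which is holomorphic and $O(1)$ for $z,w$ in a fixed disc. A tame function has a unique expansion
\[
g_0(x)+\sum_{n\ge1}\big(g_n(x)z^n+g_{-n}(x)w^n\big),
\]
and we call $g_{\pm n}$ its coefficients of order $n$. For $|\Im y|\le\theta L+O(1)$, with $\theta<1$, the terms of order at least $n$ add up to $O(\e^{n(1-\theta)})$.

In the original coordinates $F$ has the form \eqref{form}, with $u,v$ tame and $v_0=0$. By Lemma \ref{flux}, $\alpha=\int_0^1(\alpha+u)(1+\partial_yv)\,dy$, so $u_0=O(\e^2)$.

\emph{An elimination step.} Assume that $F$ has the form \eqref{form}, with $u,v$ tame and $u_0,v_0=O(\e^2)$. Assume also that the coefficients of order $n$ are $O(\mu)$, where $\mu\le1$, and that $e(n\nu)$ stays away from $1$. Define $\chi,\psi$, with terms of order $n$ only, by
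\[
(e(j\nu)-1)\chi_j=-u_j,\qquad (e(j\nu)-1)\psi_j=-v_j+\nu'\chi_j\qquad(j=\pm n).
\]
Take $(x+\chi,y+\psi)$ as new coordinates. In the variables $(x,z,w)$ this is the map $(x+\chi,ze(\psi),we(-\psi))$, which is invertible after a fixed shrinking of the domains. The new $u,v$, composed with this map, are
\[
u+\chi\circ F-\chi,\qquad v+\psi\circ F-\psi+\nu(x)-\nu(x+\chi).
\]
Thus $u,v$ change by tame functions which are $O(\mu)$ and vanish to degree $n$ in $(z,w)$. In degree $n$ the old terms are cancelled up to $O(\mu\alpha)$, because $\alpha+u_0$ and $v_0$ are $O(\alpha)$. A monomial of degree greater than $n$ contributes to a coefficient of order at most $n$ only through a factor $zw=\e^2$. So the coefficients of order $n$ become $O(\mu\alpha)$, those of lower order change by $O(\mu\e^2)$, and those of higher order change by $O(\mu)$.

For the first system we perform the steps $n=1,1$. For the second we continue, near $I_3$, with $n=2,4,1,2,4$. The coefficients of order $1$, respectively of orders $1,2,4$, are then $O(\alpha^2)$. The bounds on the changes of coordinates follow from the construction.

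\emph{The coefficient $u_0$.} In either system the area form is $W\,dx\wedge dy$, with $W$ tame and $W_0=1+O(\e^2)$. By Lemma \ref{flux}, the area between the circle $\{x\}\times\T$ and its image is $\alpha$, that is,
\[
\alpha=\int_0^1\Big(\int_0^{\alpha+u}W(x+s,y+\nu+v)\,ds\Big)(1+\partial_yv)\,dy .
\]
For real $y$ we have $u,v,\partial_yv=O(\e^2)$ and $\partial_xW=O(\e)$. Also $u_{\pm1}=O(\alpha^2)$. Hence the right side is $\alpha+u_0+O(\alpha\e^2)$, and $u_0=O(\e^{10/3})$. Now \eqref{nfest} follows from
\[
3(1-\theta_2)=5(1-\theta_3)=2.85,\qquad l(1-\theta_l)>1.7 .
\]

\emph{The resonant coefficient.} Up to $O(\alpha)$, the final coefficient $U_+=u_l$ can be computed by setting $\alpha=0$ and $w=0$. It is then a fixed polynomial in $e(\nu)$, in $(e(j\nu)-1)^{-1}$ for $0<j<l$, and in finitely many derivatives of $\nu$ and of the original $u_j,v_j$, $0<j\le l$. By admissibility, these data are within $O(\eta)$ of those of the map $g$ of Lemma \ref{coef}, with $z$ replaced by $E(M_*)z$. For that map the new coordinate $x$ is a function $I$ as in the lemma. This gives \eqref{Uval}.
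\end{proof}

\subsection{Passage through the resonances}

From now on $M=M_*+\alpha m$ with $|m|<C_0$. Unless otherwise stated we use the first coordinate system. Set
\[
\varphi(x):=\frac1\alpha\int_{x_*}^x\nu-\frac12\big(\nu(x)-\nu(x_*)\big).
\]
Then $\varphi(x+\alpha)-\varphi(x)=\nu(x)+O(\alpha^2)$ and $\alpha\varphi'=\nu+O(\alpha)$. On $[x_*,x_*+1]$ we have $\Im\nu=O(\alpha)$ and $\Im\varphi=O(1)$. Define the \emph{slow variables} $Z=\cZ(x,y)$ by
\[
a(Z)=\frac{x-x_*}\alpha,\qquad b(Z)=y-\varphi(x).
\]
By \eqref{nu} and \eqref{fixed},
\begin{equation}\label{Zper}
\cZ(x,y+1)=\cZ(x,y)+(2,3),\qquad \cZ(x-1,y)=\cZ(x,y)+\omega-(k,-k).
\end{equation}
For $R>0$ let
\[
\cW(R):=\{Z=(X,Y)\in\C^2:|\Im X|<R,\ |\Im Y|<L+R,\ |\Re a(Z)|<R\}.
\]
The number $R$ will always be independent of $k$, and error terms may depend on it.

Put $\bar x_j:=x_*+j\alpha$. Given an orbit, let $(x_j,y_j)$, $0\le j\le5k$, be its coordinates in the first system when $\bar x_j<1/8$ or $j=5k$, and in the second system otherwise. Set
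\[
Z_j=(X_j,Y_j):=\cZ(x_j,y_j)-j(1,1).
\]

\begin{lemma}\label{pass}
Fix $R$ and let $k$ be large. If $Z_0\in\cW(R)$, the orbit is defined up to time $5k$, and
\begin{equation}\label{shears}
Y_j=Y_0+\sum_\pm p_j^\pm e(\pm X_0)+o(1),\qquad X_j=X_0+\e\sum_\pm q_j^\pm e(\pm Y_j)+o(1).
\end{equation}
The numbers $p_j^\pm,q_j^\pm$ are $O(1)$ and depend neither on $Z_0$ nor on $R$. For $j=5k$ they are the numbers $p_\pm(m),q_\pm(m)$ of \eqref{pq}, for data which are independent of $m$ and within $O(\eta)$ of balanced ones.
\end{lemma}

\begin{proof}
The numbers $p_j^\pm,q_j^\pm$ will be explicit, and \eqref{shears} implies $|Z_j-Z_0|\le C_R+o(1)$ for a constant $C_R$. So by induction on $j$ we may assume that $|Z_i-Z_0|\le C_R+1$ for $i<j$. Then $a(Z_i)=O(L)$, and
\begin{equation}\label{pos}
\begin{aligned}
x_i&=\bar x_i+\alpha\,a(Z_i),\\
y_i&=\varphi(\bar x_i)+(3\nu(\bar x_i)-1)X_i+(1-2\nu(\bar x_i))Y_i+O(\alpha L^2).
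\end{aligned}
\end{equation}
In particular
\begin{equation}\label{imy}
|\Im y_i|\le|1-2\nu(\bar x_i)|\,L+O(1).
\end{equation}
By \eqref{theta}, Lemma \ref{nf} applies along the orbit. The two changes of system occur where $|1-2\nu|<\theta_2$, so they alter $Z_i$ by $O(\e^{1.9}/\alpha)=o(1)$.

At each step $a(Z_i)$ increases by $u/\alpha$, and $b(Z_i)$ by $-\nu(x_i)u/\alpha+o(\alpha)$. Therefore, on $I_l$,
\begin{equation}\label{incr}
Z_{i+1}-Z_i=\Lambda^2\sqrt\alpha\,\big(1-2\nu(x_i),\,1-3\nu(x_i)\big)\sum_\pm U_\pm(x_i)\zeta_i^\pm+o(\alpha),
\end{equation}
where $\zeta_i^\pm:=\e^{l-2}e(\pm ly_i)$. The errors add up to $o(1)$.

Let $d_i$ be the distance from $\bar x_i$ to the crossings in $I_l$. The exponent $l-2-l|1-2\nu|$ is larger than $-0.3$ on $I_l$, and for $M=M_*$ it vanishes at the crossings. So \eqref{imy} gives
\begin{equation}\label{zeta}
\zeta_i^\pm=O(\e^{-0.3})\ \text{ for all }i,\qquad \zeta_i^\pm=O(1)\ \text{ if }d_i\le1/L .
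\end{equation}

\emph{Away from the crossings.} Consider an interval of indices on which $d_i\ge L\sqrt\alpha$. We have
\[
\zeta_i^\pm=\frac{\zeta_{i+1}^\pm-\zeta_i^\pm+O(\e^{1.7}|\zeta_i^\pm|)}{e(\pm l\nu(x_i))-1}.
\]
The reciprocal of the denominator is $O(1/d_i)$, and its increments are $O(\alpha/d_i^2)$. Summing by parts and using \eqref{zeta}, the main terms of \eqref{incr} add up to
\[
\sqrt\alpha\ O\Big(\frac1{L\sqrt\alpha}+L\e^{-0.3}+\frac{L\e^{1.4}}\alpha\Big)=o(1).
\]

\emph{Near a crossing.} Let $\bar x_i=x^{(c)}+\sqrt\alpha\,\sigma_i$ with $|\sigma_i|\le L$, and let $l=l_c$. Put $V_i=X_i$ if $l=2$, and $V_i=Y_i$ if $l=3$. By the definition of the slow variables,
\[
ly_i=V_i+\phi(x_i)+i,\qquad\text{where }\phi(x):=l\varphi(x)-\frac{x-x_*}\alpha .
\]
Since $1-l\nu(x_i)=O(L\sqrt\alpha)$, formula \eqref{incr} shows that $V_i$ changes by $O(L^2\sqrt\alpha)$ in total. Let $V$ be its initial value. Taylor's formula gives
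\[
\phi(x_i)=\phi(x^{(c)})\big|_{M=M_*}+s_cm+\tfrac l2\nu'_c\sigma_i^2+O(L^3\sqrt\alpha),
\]
where the real numbers
\[
\nu'_c:=\nu'(x^{(c)}),\qquad s_c:=l\int_{x_*}^{x^{(c)}}\partial_M\nu\,dx
\]
are evaluated at $M=M_*$.

For the other component of $Z_i$, the factor in \eqref{incr} is $(-1)^{l+1}/l+O(L\sqrt\alpha)$. The sum of its increments is thus a Riemann sum, of mesh $\sqrt\alpha$, for a Fresnel integral. Up to the index $i$ it equals
\[
\frac{(-1)^{l+1}\Lambda^2}{l}\,\e^{l-2}\sum_\pm \big[U_\pm e(\pm\phi)\big](x^{(c)})\ e(\pm V\pm s_cm)\int_{-\infty}^{\sigma_i}e\big(\pm\tfrac l2\nu_c'\sigma^2\big)\,d\sigma+o(1),
\]
with the bracket evaluated at $M=M_*$. Here we used that $\e^{l-2}e(\pm V)=O(1)$.

These integrals are uniformly bounded, and the complete ones have modulus $(l|\nu'_c|)^{-1/2}$. So the full jump is
\[
\e^{l-2}\sum_\pm B_c^\pm e(\pm s_cm)e(\pm V)+o(1).
\]
By \eqref{Uval} and \eqref{nu}, $|B_c|=\Lambda^2b_cE(M_*)^l+O(\eta)$ and $s_c=s_c^*+O(\eta)$.

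The first two crossings change $Y$ by a function of $X$, and the last two change $X$ by a function of $Y$. Adding the complete or partial jumps up to time $j$ gives \eqref{shears}.
\end{proof}

\subsection{The return map}

We need coordinates near the circle $x=x_*$ in which $F$ is exactly a translation.

\begin{lemma}\label{chart}
There is a real holomorphic map $\Xi$, depending holomorphically on $m$, such that for every fixed $R$ and large $k$ one has, on $\cW(R)$,
\begin{gather*}
\Xi(Z+(1,1))=F(\Xi(Z)),\qquad \Xi(Z+(2,3))=\Xi(Z)+(0,1),\\
\cZ(\Xi(Z))=Z+O(\e^{1/3}).
\end{gather*}
\end{lemma}

\begin{proof}
Let $t=(x-x_*)/\alpha$, let $\nu_0$ be the value of $\nu(x_*)$ at $M=M_*$, and let $S(t,y):=(t+1,y+\nu_0)$. Set
\[
\Omega:=\{|\Re t|<L,\ |\Im t|<3L,\ |\Im y|<\theta_2L\}.
\]
By \eqref{nfest}, in the variables $(t,y)$ we have $F=S+g$, with $g,Dg=O(\e^{0.36})$ on the $1$-neighbourhood of $\Omega$.

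Let $h$ be bounded and holomorphic on $\Omega$, and periodic in $y$. Let $\chi$ be a smooth real function of $\Re t$, equal to $1$ for $\Re t\le-1$ and to $0$ for $\Re t\ge1$. For $|\Im t|<3L$ put
\[
\tilde h(t,y):=\frac1\pi\iint_{|\Im\tau|<3L}h(\tau,y)\,\bar\partial\chi(\tau)\,\frac{e^{-(t-\tau)^2/L^2}}{t-\tau}\,dA(\tau).
\]
Then $\bar\partial\tilde h=h\,\bar\partial\chi$, and $|\tilde h|\le CLe^{-(|\Re t|-1)^2/L^2}\sup|h|$. Hence $h_+:=\chi h-\tilde h$ is holomorphic for $\Re t>-L$, and $h_-:=(1-\chi)h+\tilde h$ is holomorphic for $\Re t<L$. The function
\[
\mathcal Sh:=\sum_{n\ge1}h_-\circ S^{-n}-\sum_{n\ge0}h_+\circ S^n
\]
is holomorphic on $\Omega\cup S(\Omega)$, is bounded by $CL^2\sup|h|$, and satisfies $(\mathcal Sh)\circ S-\mathcal Sh=h$. The operator $\mathcal S$ preserves reality and periodicity in $y$, and it does not depend on $m$.

The contraction principle gives a solution $\gamma=O(L^2\e^{0.36})$ of $\gamma=\mathcal S(g\circ(\id+\gamma))$. This equation means that $F\circ(\id+\gamma)=(\id+\gamma)\circ S$. In the variables $(t,y)$ define
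\[
\Xi(Z):=(\id+\gamma)\big(a(Z),\ b(Z)+\nu_0a(Z)\big).
\]
This makes sense on $\cW(R)$ because $|1-2\nu_0|<0.045$. The last assertion follows from $\varphi(x_*+\alpha t)=\nu_0t+O(\alpha L^2)$.
\end{proof}

By Cauchy's estimate, $\Xi$ is injective on $\cW(R)$. Define the return map
\[
P(Z):=\Xi^{-1}\big(F^{5k}(\Xi(Z))-(1,2k)\big).
\]
By \eqref{Zper}, $\cZ(x_{5k}-1,y_{5k}-2k)=Z_{5k}+\omega$, and this point lies in $\cW(R')$ for some fixed $R'$. So $P$ is well defined on $\cW(R)$. By Lemma \ref{pass}, $P(X,Y)=(X',Y')$ with
\begin{equation}\label{P}
\begin{aligned}
Y'&=Y+\rho+\sum_\pm p_\pm(m)e(\pm X)+o(1),\\
X'&=X+\alpha+\e\sum_\pm q_\pm(m)e(\pm(Y'-\rho))+o(1).
\end{aligned}
\end{equation}
The map $P$ commutes with the translations by $(1,1)$ and $(2,3)$, which generate $\Z^2$. It therefore extends to $\{|\Im X|<R,\ |\Im Y|<L+R\}$, with $P-\id$ periodic.

The pull-back by $\Xi$ of the invariant area form is $\alpha J\,dX\wedge dY$. Here $J$ is $\Z^2$-periodic, $J=1+O(\e^{1/3})$, and the form is preserved by $P$. Put $J_1(X)=\int_0^1J\,dY$, $J_0=\int_0^1J_1\,dX$, and
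\[
\Theta_0(X,Y):=\Big(\frac1{J_0}\int_0^XJ_1(s)\,ds,\ \ \frac1{J_1(X)}\int_0^YJ(X,s)\,ds\Big).
\]
Then $\Theta_0-\id$ is periodic and $o(1)$, and $\det D\Theta_0=J/J_0$.

We now fix $\eta$ so small that Lemma \ref{tune} applies to the data of Lemma \ref{pass}. For each of the two maps $m=m(M')$ that it provides, we set
\[
\Theta:=\Theta_0+(\beta,\beta'-\rho),\qquad F'_{M'}:=\Theta\circ P\circ\Theta^{-1}.
\]
Take $R$ large compared with $C_0$. Then \eqref{P} gives
\begin{equation}\label{close}
F'_{M'}=f_{M',\e E'(M')}+o(1)\qquad\text{on }\{|\Im X|<1,\ |\Im Y|<L\},
\end{equation}
and $\det DF'_{M'}=1$.

\begin{proof}[Proof of Proposition \ref{step}]
Let $M'$ be real and write $F'=F'_{M'}$. On $\R^2$, in the first coordinate system, $F$ increases $x$ by $\alpha(1+o(1))$. Hence the rule
\[
\Xi(Z+j(1,1)):=F^j(\Xi(Z)),\qquad j\in\Z,
\]
extends $\Xi$ from a strip $\{|a|<R\}$ to a diffeomorphism of $\R^2$. Indeed every orbit meets $\{|x-x_*|\le\alpha\}$, which gives surjectivity. An orbit visits $\Xi(\{0\le a<1\})$ only at times differing by at most $1$, so injectivity reduces to injectivity on the strip.

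Let $\Psi$ be $\Xi\circ\Theta^{-1}$ followed by the return to the original coordinates. It has constant Jacobian $\alpha J_0$.

\emph{Condition 1.} The first two relations hold by construction. The third follows from them and from $\Psi\circ F'=F^{5k}\circ\Psi-(1,2k)$.

\emph{Admissibility.} By Lemma \ref{mean}, the mean rotation vector of $F'$ is $\omega$. By analytic continuation this holds for all $M'\in\mathbb D$. With \eqref{close}, this shows that the new family is $\eta$-admissible for large $k$.

\emph{The derivative of $\Psi$.} Fix $R$, and let $Z$ be real with $-R\le a(Z)\le5k+R$. Write $\Theta^{-1}Z=Z^0+j(1,1)$ with $0\le j\le5k$ and $a(Z^0)$ bounded. Apply \eqref{shears} and \eqref{pos} on the complex unit polydisc around $Z^0$. There the changes of coordinates of Lemma \ref{nf} are $O(\e)$, and so is the second sum in \eqref{shears}. Cauchy's estimate gives
\begin{equation}\label{DPsi}
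D\Psi(Z)=\begin{pmatrix}o(1)&o(1)\\ O(1)&\ 1-2\nu\big(x_*+\alpha a(Z)\big)+o(1)\end{pmatrix}.
\end{equation}
The bound $O(1)$ comes from $3\nu-1$ and the $p_j^\pm$, so it does not depend on $R$. The same formulas show that $\Psi=\cZ^{-1}+O(1)$ on $\cB$.

\emph{Condition 2.} Let $|(X,Y)|_*:=\kappa|X|+|Y|$. Since $|1-2\nu|\le0.43$, we can fix $\kappa$, independent of $k$ and $R$, so that the matrix \eqref{DPsi} has norm at most $0.45$ for large $k$. We can also arrange the same bound on all of $\R^2$ for
\[
D\cZ^{-1}=\begin{pmatrix}0&0\\3\nu-1&1-2\nu\end{pmatrix}+O(\alpha).
\]

We have $\Psi\circ Q=\Psi-(1,0)$ and, by \eqref{Zper}, $\cZ^{-1}\circ Q=\cZ^{-1}-(1,0)+O(1)$. Every $Z'$ is sent into $\cB$ by a power of $Q$ with exponent $O(1+\alpha|a(Z')|)$. Therefore
\[
\Psi(Z')=\cZ^{-1}(Z')+O(1+\alpha|a(Z')|).
\]
It follows that, for $Z\in\cB$ and all $Z'$,
\[
|\Psi(Z)-\Psi(Z')|_*\le(0.45+C_1\alpha)|Z-Z'|_*+C_1,
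\]
with $C_1$ independent of $k$. For large $k$ this proves condition 2 when $|Z-Z'|_*\ge40C_1$. For smaller distances, use \eqref{DPsi} with $R$ large compared with $C_1$.

\emph{Condition 3.} By \eqref{DPsi} and $\det D\Psi=\alpha J_0$, the inverse of $D\Psi$ is $O(1/\alpha)$ on the $1$-neighbourhood of $\cB$. So $K$ can be taken to be a fixed multiple of $1/\alpha$.

\emph{Condition 4.} Choose $\delta$ so small that its product with the bound $O(1)$ in \eqref{DPsi} is less than $10^{-3}$. Let $\xi\in\{1/2,1/4\}$. A steep arc can be translated by an integer multiple of $(1,1)$ so that $x_*+\alpha a=\xi+o(1)$ along it. By \eqref{DPsi}, its image is then steep, and its height is multiplied by a factor within $2\cdot10^{-3}$ of $1-2\nu(\xi)$. Since
\[
1-2\nu_*(\tfrac12)=\tfrac{19}{45}>0.42,\qquad 1-2\nu_*(\tfrac14)=\tfrac15,
\]
and $\eta$ is small, the condition holds.
\end{proof}

\appendix
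\section{On the mean rotation vector}\label{app}

The two lemmas below are forms of the standard relation between flux and mean rotation vector. Let $\lambda:=x\,dy$.

\begin{lemma}\label{flux}
Let $F=\id+(p,q)$ have Jacobian $1$, where $p,q$ are $\Z^2$-periodic and are either smooth on $\R^2$ or holomorphic on a strip. Then the integral of $F^*\lambda-\lambda$ over any loop homotopic to $\{0\}\times\T$ equals $\int_{\T^2}p$.
\end{lemma}

\begin{proof}
The form is closed. So the integral equals $\int_0^1p\,(1+\partial_yq)\,dy$ for every $x$, and hence it equals $\int_{\T^2}p\,(1+\partial_yq)$. The Jacobian condition reads $(\partial_xp+\partial_yq)\,dx\wedge dy=-dp\wedge dq$. Multiplying by $p$ and integrating gives $\int_{\T^2}p\,\partial_yq=0$.
\end{proof}

\begin{lemma}\label{mean}
Let $F,F'$ be smooth area-preserving lifts, and let $\Psi$ be a smooth diffeomorphism with constant Jacobian satisfying condition 1 of Proposition \ref{crit}. If $F$ has mean rotation vector $\omega$, then so does $F'$.
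\end{lemma}

\begin{proof}
For an area-preserving diffeomorphism $g$ of $\R^2$ choose $S_g$ with $dS_g=g^*\lambda-\lambda$. If $g$ and $h$ commute, then $S_g\circ h+S_h$ and $S_h\circ g+S_g$ are both choices for $S_{gh}$. Hence
\[
\langle g,h\rangle:=(S_g\circ h-S_g)-(S_h\circ g-S_h)
\]
is a constant. It is antisymmetric, additive in each argument on any abelian group, and unchanged if an exact form is added to $\lambda$. Consequently, conjugation by a diffeomorphism of constant Jacobian $c$ multiplies it by $c$.

On the group generated by a lift and the integer translations one has $\langle g,h\rangle=\det(v_g,v_h)$, where $v_g:=\int_{\T^2}(g-\id)$. It is enough to check this on the generators, where it follows from Lemma \ref{flux} and its analogue with $x$ and $y$ exchanged.

Let $\omega'$ be the mean rotation vector of $F'$, and let $c$ be the Jacobian of $\Psi$. By condition 1 and \eqref{Arel}, $\Psi$ conjugates the translation by $n\in\Z^2$ to an element with $v_g=An$, and it conjugates $F'$ to an element with $v_g=A\omega$. Pairs of translations give $c=\det A$. Then
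\[
c\det(\omega',n)=\det(A\omega,An)=c\det(\omega,n)\qquad\text{for all }n\in\Z^2,
\]
so $\omega'=\omega$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AC} F.~Argentieri, L.~Corsi, \emph{On the linearization of analytic diffeomorphisms of the torus}, preprint 2024, arXiv:2404.04410.

\bibitem{A} V.I.~Arnold, \emph{Small denominators I. Mappings of the circumference onto itself}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{25} (1961), 21--86.

\bibitem{D} A.~Denjoy, \emph{Sur les courbes d\'efinies par les \'equations diff\'erentielles \`a la surface du tore}, J. Math. Pures Appl. \textbf{11} (1932), 333--375.

\bibitem{ED} D.F.~Escande, F.~Doveil, \emph{Renormalization method for computing the threshold of the large-scale stochastic instability in two degrees of freedom Hamiltonian systems}, J. Stat. Phys. \textbf{26} (1981), 257--284.

\bibitem{FK} B.~Fayad, R.~Krikorian, \emph{Some questions around quasi-periodic dynamics}, Proceedings of the International Congress of Mathematicians, Rio de Janeiro 2018, Vol.~III, World Scientific.

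\bibitem{HS} B.~Helffer, J.~Sj\"ostrand, \emph{Analyse semi-classique pour l'\'equation de Harper}, M\'em. Soc. Math. France \textbf{34} (1988).

\bibitem{H1} M.~Herman, \emph{Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations}, Publ. Math. IH\'ES \textbf{49} (1979), 5--233.

\bibitem{H2} M.~Herman, \emph{Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2}, Comment. Math. Helv. \textbf{58} (1983), 453--502.

\bibitem{J} T.~J\"ager, \emph{Linearization of conservative toral homeomorphisms}, Invent. Math. \textbf{176} (2009), 601--616.

\bibitem{K} H.~Koch, \emph{Existence of critical invariant tori}, Ergodic Theory Dynam. Systems \textbf{28} (2008), 1879--1894.

\bibitem{MMS} R.S.~MacKay, J.D.~Meiss, J.~Stark, \emph{An approximate renormalization for the break-up of invariant tori with three frequencies}, Phys. Lett. A \textbf{190} (1994), 417--424.

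\bibitem{N} A.I.~Neishtadt, \emph{Averaging, passage through resonances, and capture into resonance in two-frequency systems}, Russian Math. Surveys \textbf{69} (2014), 771--843.

\bibitem{WY} J.~Wang, H.~Yang, \emph{A question of Norton--Sullivan in the analytic case}, Int. Math. Res. Not. (2021).

\bibitem{Y1} J.-C.~Yoccoz, \emph{Conjugaison diff\'erentiable des diff\'eomorphismes du cercle dont le nombre de rotation v\'erifie une condition diophantienne}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{17} (1984), 333--359.

\bibitem{Y2} J.-C.~Yoccoz, \emph{Th\'eor\`eme de Siegel, nombres de Bruno et polyn\^omes quadratiques}, Ast\'erisque \textbf{231} (1995), 3--88.

\bibitem{Y3} J.-C.~Yoccoz, \emph{Analytic linearization of circle diffeomorphisms}, in Dynamical systems and small divisors (Cetraro, 1998), Lecture Notes in Math. 1784, Springer, 2002, 125--173.

\end{thebibliography}
\end{document}
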